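# Sampling by Convex Minimization and Peaceman–Rachford Splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sampling from a strongly log-concave density on $\mathbb R^d$ reduces to solving one convex minimization problem with a Gaussian linear term. The number of variables is $d$ times a polylogarithmic factor. The reduction preserves sums, strong convexity and smoothness. Hence the leveraged Peaceman–Rachford splitting (PRS) of Briceño-Arias and Roldán samples from $e^{-f-g}$ at the same linear rate at which it minimizes $f+g$, and the number of iterations is logarithmic in $d$. Other optimization methods transfer as well. Without rounding or a warm start, we sample from a polytope with $n$ facets in $\widetilde O(nd^2)$ arithmetic operations and, at fixed accuracy, from a symmetric convex body with $\widetilde O(d^2)$ membership queries.

## 1. Introduction

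We study the sampling counterpart of minimizing a sum of two convex functions. Let $\sigma>0$ and $\kappa\ge1$. We call $V\colon\mathbb R^d\to\mathbb R$ *$(\sigma,\kappa)$-regular* if $V=V_1+V_2$, where $V_1$ is $\sigma$-strongly convex with $\kappa\sigma$-Lipschitz gradient, and $V_2$ is convex and $\sqrt{\kappa\sigma}$-Lipschitz. We denote by $\pi_V$ the probability measure proportional to $e^{-V}$.

**Problem 1.1.** Let $\rho,\mu,\alpha,\beta\ge0$ satisfy $\max\{\alpha\rho,\beta\mu\}<1$, $\alpha+\beta>0$ and $\sigma:=\rho+\mu>0$. Let $f,g\colon\mathbb R^d\to\mathbb R$ be $\rho$- and $\mu$-strongly convex, with $\alpha$- and $\beta$-cocoercive subdifferentials, and suppose that $V=f+g$ is $(\sigma,\kappa)$-regular. The task is to draw a point whose law is close to $\pi_V$.

In Bayesian imaging, $\pi_V$ is the posterior distribution and the minimizer of $V$ is its mode. For the mode, Briceño-Arias and Roldán [1] move quadratic terms between $f$ and $g$ and obtain a variant of PRS with the dimension-free linear rate
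$$
r^*=\frac{\sqrt{(1+\beta\rho)(1+\alpha\mu)}-\sqrt{(\alpha+\beta)(\rho+\mu)}}{\sqrt{(1+\beta\rho)(1+\alpha\mu)}+\sqrt{(\alpha+\beta)(\rho+\mu)}}. \tag{1.1}
$$

Splitting ideas have entered sampling through proximal Langevin methods [2], split Gibbs samplers [3] and proximal samplers [4]. The iteration bounds in these works grow like a power of $d$. For smooth $V$, parallel Langevin methods need $\kappa$ times a polylogarithmic number of rounds [5], and a $\sqrt\kappa$ rate holds for the underdamped dynamics in continuous time [6]. Another approach is to minimize a randomly perturbed objective. This is exact for Gaussian targets [7], but for other targets it is used with a reweighting or Metropolis correction [8].

We show that a perturbed minimization needs no correction if the unknown is a *surface*. We take a trigonometric polynomial $\phi$ from a two-dimensional torus into $\mathbb R^d$, and we minimize $\int V(\phi)$ plus an explicit quadratic form and a Gaussian linear term. With $O(\log^4(\kappa d/\varepsilon))$ Fourier coefficients, the value of the minimizer at the origin has law within $\varepsilon/\sqrt\sigma$ of $\pi_V$ in Wasserstein distance (Theorem 3.3). As a consequence, PRS solves Problem 1.1 at the rate (1.1) (Theorem 3.4).

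The underlying identity is the dimensional reduction of Parisi and Sourlas [9], which states that the solution of a certain elliptic equation with white noise on the plane has a Gibbs law at each point. Rigorous supersymmetric proofs are given in [10, 11]. Our contribution is a finite-dimensional version with exponentially small error. It uses a power of the Laplacian that grows logarithmically with the required accuracy, so that both the size of the domain and the number of frequencies stay polylogarithmic. To the best of our knowledge, this reduction and its algorithmic consequences are new.

Section 2 fixes the notation and Section 3 contains the two main theorems. Section 4 gives applications, including uniform sampling from convex bodies.

## 2. Notation and preliminaries

The letters $C,c$ denote positive absolute constants, and $\widetilde O$ hides polylogarithmic factors. We write $|\cdot|$ for the Euclidean norm and $W_p$ for the Wasserstein distances. For functions, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$.

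Let $m\ge2$ be an integer and set $\ell=C_0m^2$, where the absolute constant $C_0\ge32$ is fixed in Proposition 3.2. Let $\mathbb T=\mathbb R^2/\ell\mathbb Z^2$. Let $\mathcal H\subset L^2(\mathbb T;\mathbb R^d)$ be the space of trigonometric polynomials with frequencies $p\in(2\pi/\ell)\mathbb Z^2$, $|p|\le4$, and let $\Pi$ be the projection onto $\mathcal H$. Then $\dim\mathcal H=Md$ with $M\le Cm^4$.

On $\mathbb T$ and on $\mathbb R^2$ we set
$$
A=(-\Delta)^m,\qquad S=4\pi m(-\Delta)^{m-1},\qquad \|u\|_A^2=\langle u,(I+A)u\rangle ,
$$
and $\|\cdot\|_*$ is the norm dual to $\|\cdot\|_A$. Fourier expansion gives, with constants independent of $m$ and $\ell$,
$$
\|u\|_\infty\le C\|u\|_A,\qquad \|(I-\Pi)\delta_xv\|_*\le C4^{-m}|v|,\qquad |\langle u,S\partial_iu'\rangle|\le4\pi m\|u\|_A\|u'\|_A. \tag{2.1}
$$
Here $\delta_x$ is the Dirac mass and $v\in\mathbb R^d$. By Bernstein's inequality, differentiating an element of $\mathcal H$ in a unit direction multiplies its supremum norm by at most $4$. By duality, this holds for every norm on $\mathbb R^d$.

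Let $\Gamma_1$ be a $\mathbb Z^2$-periodic solution of $\Delta\Gamma_1=\delta_0-1$ on the unit torus, and set $\Gamma=\Gamma_1(\cdot/\ell)$. The function $\Gamma_1-\frac1{2\pi}\log|\cdot|$ is real analytic near $0$, and $|\nabla\Gamma_1|\le C/\operatorname{dist}(\cdot,\mathbb Z^2)$. Every $C^1$ function $w$ on $\mathbb T$ with zero mean satisfies
$$
w(0)=-\sum_{i=1}^2\int_{\mathbb T}\partial_i\Gamma\,\partial_iw. \tag{2.2}
$$

Finally, if $V$ is $1$-strongly convex, the Talagrand and logarithmic Sobolev inequalities [12] state that every probability density $\nu$ satisfies
$$
W_2^2(\nu,\pi_V)\le2\,\mathrm{KL}(\nu\,|\,\pi_V)\le\int|\nabla\log\nu+\nabla V|^2\,d\nu. \tag{2.3}
$$

## 3. Main results

**Definition 3.1.** Let $V$ be proper, lower semicontinuous and $\sigma$-strongly convex. Let $\xi$ be a centered Gaussian vector in $\mathcal H$ with covariance $\sigma S$. We define
$$
\phi_V=\operatorname*{argmin}_{\phi\in\mathcal H}\ \frac\sigma2\langle\phi,A\phi\rangle-\langle\xi,\phi\rangle+\int_{\mathbb T}V(\phi(x))\,dx. \tag{3.1}
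$$

The objective is $\sigma$-strongly convex for $\|\cdot\|_A$, and the law of $\phi_V(x)$ does not depend on $x$. Moreover,
$$
\mathsf E\|\xi\|_*^2\le4\pi m\sigma Md\le C\sigma dm^5. \tag{3.2}
$$

We begin with a deterministic estimate for the linearization of (3.1).

**Proposition 3.2.** Let $H$ be a measurable field of symmetric $d\times d$ matrices on $\mathbb T$ with $I\preceq H\preceq\kappa I$. For a distribution $\zeta$, let $G\zeta$ be the unique $u\in\mathcal H$ such that $\Pi(A+H)u=\Pi\zeta$. Define a matrix $\Theta$ by
$$
\Theta v=-\sum_{i=1}^2\int_{\mathbb T}\partial_i\Gamma(x)\,H(x)\,\big(GS\partial_iG(\delta_0v)\big)(x)\,dx .
$$
If $C_0$ is large enough, then $\|\Theta-I\|_{\rm op}\le C\kappa^{5/2}3^{-m}$.

*Proof.* Let $v$ and $v'$ be unit vectors.

*Step 1: removing the projection.* Let $u_{x,v}=(A+H)^{-1}\delta_xv$ on $\mathbb T$, with no restriction on the frequencies. By (2.1), both $u_{x,v}$ and $G(\delta_xv)$ have $A$-norm at most $C$. Since $(I+A)u_{x,v}=\delta_xv-(H-I)u_{x,v}$, we obtain $\|(I-\Pi)u_{x,v}\|_A\le C\kappa4^{-m}$.

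Now $G(\delta_xv)$ is the best approximation of $u_{x,v}$ in $\mathcal H$ for the quadratic form of $A+H$. That form lies between $\|\cdot\|_A^2$ and $\kappa\|\cdot\|_A^2$. Hence
$$
\|u_{x,v}-G(\delta_xv)\|_A\le C\kappa^{3/2}4^{-m}.
$$
Set $w_i=(A+H)^{-1}S\partial_iu_{0,v}$. By symmetry of the two inverses,
$$
v'\cdot\big(GS\partial_iG(\delta_0v)\big)(x)=\langle G(\delta_xv'),S\partial_iG(\delta_0v)\rangle,\qquad v'\cdot w_i(x)=\langle u_{x,v'},S\partial_iu_{0,v}\rangle .
$$
By (2.1), these numbers differ by at most $Cm\kappa^{3/2}4^{-m}$. Since $\int_{\mathbb T}|\nabla\Gamma|\le C\ell$,
$$
\Big|\Theta v+\sum_i\int_{\mathbb T}\partial_i\Gamma\,Hw_i\Big|\le Cm\ell\kappa^{5/2}4^{-m}. \tag{3.3}
$$

*Step 2: decay on the plane.* Extend $H$ periodically and let $U=(A+H)^{-1}\delta_0v$ on $\mathbb R^2$. We use the Combes–Thomas argument [13]. For $\eta\in\mathbb C^2$ with $|\eta|\le1/(32m)$, the operator $A_\eta=e^{\eta\cdot x}Ae^{-\eta\cdot x}$ has symbol $z^m$, where $z=|p|^2+2ip\cdot\eta-\eta\cdot\eta$.

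If $|p|\ge1/2$, then $|z/|p|^2-1|\le1/(4m)$, and so $\operatorname{Re}z^m\ge|p|^{2m}/2$. If $|p|\le1/2$, then $|z^m|\le1/10$. In both cases,
$$
1+\operatorname{Re}z^m\ge\tfrac12(1+|p|^{2m}).
$$
By the Lax–Milgram theorem, $U_\eta=(A_\eta+H)^{-1}\delta_0v$ exists, is holomorphic in $\eta$, and satisfies $\|U_\eta\|_A\le C$. For purely imaginary $\eta$ we have $U_\eta=e^{\eta\cdot x}U$. Testing against compactly supported functions, analytic continuation extends this equality to all the $\eta$ considered. Therefore
$$
|U(x)|\le Ce^{-|x|/(32m)}, \tag{3.4}
$$
and the local Sobolev norms of $U$ of order $m$ also decay exponentially.

We may thus multiply $U$ by polynomials and test its equation against them. Since $Ax_i-x_iA=-S\partial_i/(2\pi)$ and $x_i\delta_0=0$,
$$
(A+H)(x_iU)=-\tfrac1{2\pi}S\partial_iU. \tag{3.5}
$$
Since $A$ annihilates every polynomial $q$ of degree less than $2m$,
$$
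\int_{\mathbb R^2}q\,HU=q(0)v. \tag{3.6}
$$

*Step 3: evaluating the integral.* By uniqueness on $\mathbb T$, $u_{0,v}$ is the periodization of $U$. By (3.5), $w_i$ is then the periodization of $-2\pi x_iU$. Hence
$$
-\sum_i\int_{\mathbb T}\partial_i\Gamma\,Hw_i=\int_{\mathbb R^2}\omega(x/\ell)H(x)U(x)\,dx,\qquad\text{where }\ \omega(x)=2\pi\,x\cdot\nabla\Gamma_1(x). \tag{3.7}
$$
The function $\omega$ is real analytic near $0$ and $\omega(0)=1$. This is where the dimension two of $\mathbb T$ is essential.

Let $q$ be the Taylor polynomial of $\omega$ of degree $2m-1$. Then
$$
|\omega(x)-q(x)|\le\frac{(C|x|)^{2m}}{\operatorname{dist}(x,\mathbb Z^2)}\qquad\text{on }\mathbb R^2 .
$$
Near $0$ this is Cauchy's estimate, and elsewhere it follows by bounding $\omega$ and $q$ separately. By (3.4) and (3.6), the right side of (3.7) differs from $v$ by at most
$$
C\kappa\,\sup_x\Big[(C|x|/\ell)^{2m}e^{-|x|/(64m)}\Big]\int_{\mathbb R^2}\frac{e^{-|x|/(64m)}}{\operatorname{dist}(x/\ell,\mathbb Z^2)}\,dx\le C\kappa\ell^2\Big(\frac{Cm^2}{\ell}\Big)^{2m}.
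$$
None of these constants depends on $C_0$. Choose $C_0$ so that $Cm^2/\ell\le1/4$, and combine with (3.3). ∎

**Theorem 3.3.** Let $V$ be $(\sigma,\kappa)$-regular. Then
$$
\sigma\,W_2^2\big(\mathrm{Law}\,\phi_V(0),\pi_V\big)\le Cd\kappa^4e^{-m/5}.
$$
In particular, for $\varepsilon\in\,]0,1/2]$, the error $\varepsilon/\sqrt\sigma$ is attained with $O(d\log^4(\kappa d/\varepsilon))$ variables in (3.1).

*Proof.* By rescaling we may take $\sigma=1$. If $V$ and $\widetilde V$ are $1$-strongly convex and $|V-\widetilde V|\le a$, then strong convexity and (2.3) give
$$
\|\phi_V-\phi_{\widetilde V}\|_A^2\le2\ell^2a,\qquad W_2^2(\pi_V,\pi_{\widetilde V})\le4a. \tag{3.8}
$$

First suppose that $V_2=0$. By Gaussian mollification and (3.8), we may assume that $V$ is smooth with bounded third derivatives. The optimality condition
$$
A\phi+\Pi\nabla V(\phi)=\xi \tag{3.9}
$$
defines a smooth map $\xi\mapsto\phi$ on $\mathcal H$ with bounded first and second derivatives. Its derivative is the operator $G$ of Proposition 3.2 for $H=\nabla^2V(\phi)$.

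Set $Y=\phi(0)$ and $w=\nabla V(\phi)$. Since $S$ annihilates constants, $\xi$ has zero mean on $\mathbb T$. By (3.9), so does $w$. Differentiating (3.9) in $x_i$ gives $\partial_i\phi=G\partial_i\xi$. Writing $D$ for the derivative in $\xi$, we therefore have
$$
\partial_iw(x)=Dw(x)[\partial_i\xi],\qquad\text{where }\ Dw(x)[\zeta]=H(x)(G\zeta)(x).
$$

Let $F\in C_c^\infty(\mathbb R^d)$. The gradient of $F(Y)$ with respect to $\xi$ is $G(\delta_0\nabla F(Y))$. Gaussian integration by parts yields, componentwise,
$$
\mathsf E[F(Y)\partial_iw(x)]=\mathsf E\big[H(x)\big(GS\partial_iG(\delta_0\nabla F(Y))\big)(x)\big]+\mathsf E\big[F(Y)\operatorname{tr}\big(D^2w(x)\,\partial_iS\big)\big].
$$
The trace vanishes because $D^2w(x)$ is symmetric and $\partial_iS$ is antisymmetric. Thus (2.2) and Proposition 3.2 give
$$
\mathsf E[F(Y)\nabla V(Y)]=\mathsf E[\Theta\nabla F(Y)],\qquad\|\Theta-I\|_{\rm op}\le\theta:=C\kappa^{5/2}3^{-m}. \tag{3.10}
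$$

With $\Theta=I$, this would be the integration by parts formula that characterizes $\pi_V$. To control the error we smooth the law of $Y$, as is done for Stein kernels in [14]. Let $Z$ be an independent standard Gaussian vector, and let $\nu_s$ be the density of $Y_s=Y+\sqrt sZ$. Apply (3.10) to $F(\cdot+\sqrt sZ)$ and integrate by parts in $Z$. This gives
$$
\mathsf E\nabla F(Y_s)=\mathsf E\big[F(Y_s)\big(\nabla V(Y)-(\Theta-I)Z/\sqrt s\big)\big].
$$
Hence $-\nabla\log\nu_s(Y_s)=\mathsf E[\nabla V(Y)-(\Theta-I)Z/\sqrt s\mid Y_s]$. By (2.3) and Jensen's inequality,
$$
W_2^2(\nu_s,\pi_V)\le2d(\kappa^2s+\theta^2/s).
$$
Take $s=\theta/\kappa$ and use $\mathsf E|Y-Y_s|^2=ds$. We obtain
$$
W_2^2(\mathrm{Law}\,Y,\pi_V)\le9d\kappa\theta\le Cd\kappa^43^{-m}. \tag{3.11}
$$

In general, replace $V_2$ by its Moreau envelope of parameter $3^{-m/5}$. This changes $V$ by at most $\kappa3^{-m/5}$, and the new gradient is $(\kappa+3^{m/5})$-Lipschitz. By (2.1), (3.8) and (3.11), the squared distance is at most $C(d\kappa^4+m^4\kappa)3^{-m/5}$, and the result follows. ∎

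We now apply splitting to (3.1). In the context of Problem 1.1, set $f_0=f-\frac\rho2|\cdot|^2$, $g_0=g-\frac\mu2|\cdot|^2$ and $T=(I+A)^{-1/2}$. For $\psi\in\mathcal H$, define
$$
\hat f(\psi)=\frac\rho2\|\psi\|^2+\int_{\mathbb T}f_0(T\psi)-\langle\xi,T\psi\rangle,\qquad \hat g(\psi)=\frac\mu2\|\psi\|^2+\int_{\mathbb T}g_0(T\psi).
$$
We use the parameters of [1, Remark 3.5], namely
$$
\delta^*=\frac{\alpha\mu-\beta\rho}{\beta(1+\alpha\mu)+\alpha(1+\beta\rho)},\qquad \tau^*=\frac{\beta(1+\alpha\mu)+\alpha(1+\beta\rho)}{\sqrt{(\alpha+\beta)(\rho+\mu)(1+\alpha\mu)(1+\beta\rho)}}.
$$

**Theorem 3.4.** In the context of Problem 1.1, set $\tilde f=\tau^*(\hat f+\frac{\delta^*}2\|\cdot\|^2)$ and $\tilde g=\tau^*(\hat g-\frac{\delta^*}2\|\cdot\|^2)$. Draw $\xi$ once, let $z_0\in\mathcal H$ be a constant function, and iterate
$$
\begin{aligned}
\psi_n&=\operatorname{prox}_{\tilde f}z_n,\qquad Y_n=(T\psi_n)(0),\\
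z_{n+1}&=z_n+2\big(\operatorname{prox}_{\tilde g}(2\psi_n-z_n)-\psi_n\big).
\end{aligned}\tag{3.12}
$$
Then the following hold.

1. The functions $\hat f$ and $\hat g$ have the strong convexity and cocoercivity constants of $f$ and $g$, respectively. Their sum is minimized at $T^{-1}\phi_V$.
2. Let $\bar z\in\mathbb R^d$ be the fixed point of the same splitting applied to $(f,g)$. For every $n$,
$$
W_2(\mathrm{Law}\,Y_n,\pi_V)\le C\kappa^2\sqrt{d/\sigma}\,e^{-m/10}+C(r^*)^n\Big(m^2|z_0-\bar z|+\frac{\tau^*\sqrt{\sigma dm^5}}{1-r^*}\Big).
$$

*Proof.* 1: The function $f_0$ is convex. If $\alpha>0$, its gradient is $(\alpha^{-1}-\rho)$-Lipschitz. Since $\|T\|\le1$, the function $\psi\mapsto\int f_0(T\psi)$ inherits both properties. The Baillon–Haddad theorem gives the claim for $\hat f$, and $\hat g$ is treated in the same way. The substitution $\phi=T\psi$ turns $\hat f+\hat g$ into the objective of (3.1).

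2: By item 1 and [1, Theorem 3.4], the map $z_n\mapsto z_{n+1}$ is $r^*$-Lipschitz, and its fixed point $z^*$ satisfies $\operatorname{prox}_{\tilde f}z^*=T^{-1}\phi_V$. Hence (2.1) yields
$$
|Y_n-\phi_V(0)|\le C(r^*)^n\|z_0-z^*\|.
$$
For $\xi=0$, the map commutes with translations of $\mathbb T$ and acts on constant functions as the splitting for $(f,g)$. Its fixed point is then $\bar z$. The linear term changes the map by at most $2\tau^*\|T\xi\|=2\tau^*\|\xi\|_*$ at every point. Therefore $\|z^*-\bar z\|\le2\tau^*\|\xi\|_*/(1-r^*)$. We conclude by (3.2) and Theorem 3.3. ∎

**Remark 3.5.**

1. The number of iterations is $(1-r^*)^{-1}$ times a logarithm of the data, just as for minimization. One of the two functions may be nonsmooth.
2. Each half-step involves only $f$ or only $g$, and passes $M$ vectors of $\mathbb R^d$ to the other.
3. The proximity operators in (3.12) are those of integral functionals. Section 4 gives cases in which they decompose. We do not claim that polylogarithmically many pointwise evaluations of a black-box $V$ suffice.

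## 4. Applications

This section contains complexity bounds only. We have not optimized the constants or run numerical experiments.

### 4.1. Smooth potentials

Suppose that $V_2=0$ and that the minimizer $y^*$ of $V$ is known. Replace the integral in (3.1) by the Riemann sum on a square grid of mesh $h<\pi/4$. This sum is exact for products of two elements of $\mathcal H$. Hence, in the variable $\psi=T^{-1}\phi$, the objective is $\sigma$-strongly convex with $\kappa\sigma$-Lipschitz gradient.

For $\zeta\in\mathcal H$, Bernstein's inequality shows that $x\mapsto\nabla V(\phi_V(x))\cdot\zeta(x)$ has Lipschitz constant at most $C\kappa\sigma\|\phi_V-y^*\|_A\|\zeta\|_A$. The discretization therefore moves the minimizer, in $A$-norm, by at most
$$
C\kappa\ell^2h\|\phi_V-y^*\|_A\le C\kappa\ell^2h\|\xi\|_*/\sigma .
$$
By (3.2) and Theorem 3.3, Nesterov's method attains $W_2\le\varepsilon/\sqrt\sigma$ in $O(\sqrt\kappa\log(\kappa d/\varepsilon))$ rounds. Each round consists of $\widetilde O(\kappa^2d/\varepsilon^2)$ parallel evaluations of $\nabla V$.

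For a generalized linear model $V(y)=\frac\sigma2|y|^2+\sum_jh_j((By)_j)$, the matrix $B$ can be applied directly to the $M$ Fourier coefficients. The whole run then uses $\widetilde O(\sqrt\kappa)$ products with $B$ and $B^\top$, besides scalar quadratures.

### 4.2. Image processing

Consider the model of [1, Section 4.2]. There $f(y)=\frac12|By-y_0|^2$ and $g(y)=\sum_jh((Wy)_j)$, where $W$ is an orthogonal wavelet transform and $h$ is a multiple of the Huber function. We may also take $h$ to be a multiple of $|\cdot|$.

The function $\hat f$ separates over frequencies, so its step consists of $M$ linear systems with matrices $B^\top B+c_pI$. The function $\hat g$ separates over wavelet coefficients, so its step consists of $d$ independent convex problems in dimension $M$. A posterior sample thus requires $\widetilde O((1-r^*)^{-1})$ such linear solves. For the first tomography instance in [1], $r^*\approx0.80$, although $\kappa\approx1.4\cdot10^6$.

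### 4.3. Convex bodies

Let $K\subset\mathbb R^d$ be a convex body that contains the unit ball and lies in the ball of radius $R$ about the origin. Random-walk methods first round $K$, which takes $\widetilde O(d^{3.5})$ membership queries in [15]. For a polytope with $n$ facets, the method of [16] mixes in $\widetilde O(n^{1/3}d^{4/3})$ steps, each involving linear systems. Linear optimization alone requires nearly $d^2$ membership queries [17].

**Theorem 4.1.** Let $\varepsilon\in\,]0,1/2]$. A point whose law is within $\varepsilon$ in total variation of the uniform law on $K$ can be drawn at the following cost, where $\widetilde O$ hides powers of $\log(dR/\varepsilon)$.

1. If $K$ is given by $n$ linear inequalities, $\widetilde O(nd^2)$ arithmetic operations suffice.
2. If $K=-K$ is given by a membership oracle, $\widetilde O(d^2/\varepsilon)$ queries suffice.

*Proof.* It is enough to reach the error $C\varepsilon$. Let $\gamma$ be the gauge of $K$, which is $1$-Lipschitz. Set
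$$
\sigma=\varepsilon/R^2,\qquad Q(\phi)=\tfrac\sigma2\|\phi\|_A^2-\langle\xi,\phi\rangle,\qquad b=-\min_{\mathcal H}Q=\|\xi\|_*^2/(2\sigma).
$$
Let $\phi_K$ minimize $Q$ over $\{\phi\in\mathcal H:\phi(\mathbb T)\subset K\}$, and let $\pi_K\propto e^{-\sigma|y|^2/2}1_K$.

Suppose that $\phi(\mathbb T)\subset(1+a)K$ and $Q(\phi)\le Q(\phi_K)+a'$, with $a,a'\ge0$. Then $\phi/(1+a)$ is feasible and has value at most $Q(\phi)+ab$. Strong convexity and (2.1) give
$$
\|\phi-\phi_K\|_\infty\le aR+C\sqrt{(a'+ab)/\sigma}. \tag{4.1}
$$

*The law of $\phi_K(0)$.* Let $V=\frac\sigma2|\cdot|^2+\Lambda(\gamma-1)_+$, where $\Lambda=e^{m/100}\ge2d$. This function is $(\sigma,\Lambda^2/\sigma)$-regular. Integration over the level sets of $\gamma$ gives $\mathrm{KL}(\pi_K|\pi_V)\le Cd/\Lambda$.

By minimality, $Q(\phi_V)\le Q(\phi_K)$ and $\Lambda\int(\gamma(\phi_V)-1)_+\le b$. Let $a=\max_x(\gamma(\phi_V(x))-1)_+$. By Bernstein's inequality, $\gamma\circ\phi_V$ is $4R(1+a)$-Lipschitz. Integrating near its maximum gives $a^3/(1+a)^2\le CR^2b/\Lambda$. Also, $\mathsf Eb^2\le C(dm^5)^2$ by (3.2), since $\xi$ is Gaussian. Combining (4.1), (2.3) and Theorem 3.3, we get
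$$
W_1(\mathrm{Law}\,\phi_K(0),\pi_K)\le(CdR/\varepsilon)^Ce^{-cm}. \tag{4.2}
$$

*Reduction to approximate minimization.* Let $t=(\varepsilon/(dRm))^{C_1}$ for a large constant $C_1$. Choose $m=O(\log(dR/\varepsilon))$ so that (4.2) is at most $t^2$. With probability at least $1-\varepsilon$ we have $b\le Cdm^5/\varepsilon$, and we work on this event. Note that $\|\phi_K\|_A\le\sqrt{8b/\sigma}$.

Let $\mathcal S$ be the $\|\cdot\|_A$-ball of radius $ct$ about $(1-t)\phi_K$, and set $s^*(x)=1-\gamma(\phi_K(x))$. Every $\phi\in\mathcal S$ satisfies
$$
1-\gamma(\phi(x))\ge\tfrac12(s^*(x)+t)\ \text{ for all }x,\qquad Q(\phi)\le Q(\phi_K)+Ct(1+b). \tag{4.3}
$$
Call $\phi$ *good* if $\phi(\mathbb T)\subset(1+Ct)K$ and $Q(\phi)\le\max_{\mathcal S}Q$. By (4.1), a good $\phi$ satisfies $|\phi(0)-\phi_K(0)|\le\varepsilon^2/d^2$.

Given a good $\phi$, we output $\phi(0)+\varepsilon d^{-2}Z$ with $Z$ standard Gaussian. By (4.2), this is within $C\varepsilon$ in total variation of the same smoothing of $\pi_K$. The measure $\pi_K$ is within $\varepsilon$ of uniform. A translation by $v$ changes the uniform law by at most $d|v|$, so the smoothing changes it by at most $\varepsilon$. It thus remains to find a good $\phi$.

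1: We use the cutting-plane method of [18]. In dimension $D$, given a separation oracle for a convex set that contains a ball, it finds a point of the set with high probability using $O(D\log L)$ oracle calls and $O(D^3\log L)$ further operations. Here $L$ is $D$ times the ratio of the outer to the inner radius.

At a query $\phi$, we compute the $n$ scalar polynomials $a_j\cdot\phi$, where $K=\{y:a_j\cdot y\le1\text{ for all }j\}$. This takes $\widetilde O(nd)$ operations. For each of them, we either find a point where it exceeds $1$ or certify that it is at most $1+t$. After rounding the coefficients, this is a real algebraic problem in four variables of polylogarithmic degree and bit length, so it takes polylogarithmic time [19].

If some constraint is violated, we return it as a cut. Otherwise we record $\phi$ and cut with $\nabla Q(\phi)$. Until a good point is recorded, every answer separates the query from $\mathcal S$. Hence, with high probability, a good point is recorded within $\widetilde O(d)$ calls. We repeat $O(\log(1/\varepsilon))$ times and keep the recorded point with the least value of $Q$. The cost is $\widetilde O(nd^2+d^3)=\widetilde O(nd^2)$.

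2: See the Appendix. ∎

Item 2 counts queries only. We do not know whether its symmetry assumption can be removed.

## 5. Appendix: Proof of item 2 of Theorem 4.1

Bisection computes $\gamma(y)$ within $t$ using $\widetilde O(1)$ queries. By [20], approximate separation reduces to $\widetilde O(d)$ membership queries. Applied just outside $y/\gamma(y)$, it gives a vector $u$ such that $u\cdot y'\le1$ on $K$ and $u\cdot y\ge(1-t)\gamma(y)$. We call $u$ a *support vector* at $y$. The failure probability can be made polynomially small, and we absorb it in $\varepsilon$.

For uniform $X\in K$ we have $\mathsf P(1-\gamma(X)\le s)\le ds$. The measure $\pi_K$ has density at most $2$ with respect to the uniform law, and $1/(1-\gamma+t)$ is $t^{-2}$-Lipschitz on $K$. Hence (4.2) gives
$$
\mathsf EJ\le C\ell^2d\log(1/t),\qquad\text{where }\ J=\int_{\mathbb T}\frac{dx}{s^*(x)+t}.
$$
Let $c_1$ be a small constant. We can choose $N=\widetilde O(d/\varepsilon)$ so that $J\le c_1N$ with probability at least $1-\varepsilon$. Fix $\xi$ in this event.

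We maintain a log-concave density $p$ on $\mathcal H$, initially uniform on the $\|\cdot\|_A$-ball of radius $1+\sqrt{8b/\sigma}$. A *cut* restricts $p$ to a half-space and renormalizes it. By Grünbaum's inequality [21], a cut that does not keep the centroid in its interior removes mass at least $1/e$. We also use reweighting by affine functions, an idea employed for a different search problem in [22].

**One iteration.** Let $\psi$ be the centroid of $p$. Evaluate $\gamma(\psi)$ at the vertices of a square grid whose mesh is a constant less than $1/20$. If at any time a computed value exceeds $1+4t$, a support vector gives a constraint $u\cdot\phi(x)\le1$ violated by $\psi$. We cut with it and end the iteration.

Otherwise, Bernstein's inequality for the norm $\gamma$ gives $\gamma(\psi)\le2$ on $\mathbb T$. Bilinear interpolation then shows that, on a square of side $h$, $\gamma(\psi)$ exceeds its largest vertex value by at most $8h^2$. Call a square *active* if some computed vertex value is at least $1-8h^2$. We subdivide the active squares level by level until one of two cases occurs.

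*(a) No square is active, or $h^2\le t$.* Then $\psi(\mathbb T)\subset(1+Ct)K$. We record $\psi$ and cut with $\nabla Q(\psi)$. This cut keeps $\mathcal S$ unless $\psi$ is good.

*(b) More than $N$ squares of side $h>\sqrt t$ are active.* Draw $x$ uniformly from their union. Let $x_0$ be a vertex that made its square active, let $u$ be a support vector at $\psi(x_0)$, and set $\chi=1-u\cdot\psi$. Then $\chi(x_0)\le10h^2$. Since $K$ is symmetric, Bernstein's inequality gives $|\nabla^2\chi|\le32$.

If $\chi$ is negative somewhere, we cut with that violated constraint. Otherwise $|\nabla\chi|^2\le64\chi$, and hence $\chi(x)\le C_2h^2$. The affine function $\lambda(\phi)=1-u\cdot\phi(x)$ then has mean $\mathsf E_p\lambda=\chi(x)\le C_2h^2$. There are two possibilities.

- If $\mathsf E_p\lambda_+>2C_2h^2$, then $\mathsf E_p\lambda_-\ge\frac13\mathsf E_p|\lambda|$. The $L^1$ and $L^2$ norms of an affine function under a log-concave law are comparable [21]. By Cauchy–Schwarz, $p\{\lambda<0\}\ge c$. We cut with $\lambda\ge0$.
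- Otherwise, we replace $p$ by $p\lambda_+/\mathsf E_p\lambda_+$, which is log-concave. By (4.3), this multiplies the density on $\mathcal S$ by at least $(s^*(x)+t)/(4C_2h^2)$.

An iteration visits $O(\log(1/t))$ levels and computes at most one support vector. It therefore uses $\widetilde O(N+d)$ queries.

**Number of iterations.** Let $\Psi=1/\inf_{\mathcal S}p$. Since $p$ is a probability density, $\Psi\ge\operatorname{vol}\mathcal S$. Until a good point is recorded, every cut keeps $\mathcal S$ and multiplies $\Psi$ by at most $1-c$. In case (b), the active squares have total area at least $Nh^2$, so
$$
\mathsf E_x\frac{4C_2h^2}{s^*(x)+t}\le\frac{4C_2J}{N}\le4C_2c_1 .
$$
Choose $c_1$ so that this is at most $c/2$. Then each iteration that records no good point multiplies $\Psi$ by at most $1-c/2$ in conditional expectation. Hence the probability that no good point is recorded in $k$ iterations is at most
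$$
(1-c/2)^k\Big(\frac{C(1+\sqrt{8b/\sigma})}{t}\Big)^{Md}.
$$
This is less than $\varepsilon$ for some $k=\widetilde O(d)$. The recorded point with the least value of $Q$ is then good, and the total number of queries is $\widetilde O(d^2/\varepsilon)$. ∎
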